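# Irregular Aubry–Mather sets of $C^\infty$ twist maps at every irrational rotation number

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every irrational $\alpha$, including the golden mean, we construct three $C^\infty$ exact symplectic twist maps. The first has a nondifferentiable invariant circle on which it is conjugate to the rotation by $\alpha$. The second has an invariant circle of rotation number $\alpha$ with a wandering arc. The third has an action-minimizing Aubry–Mather set of rotation number $\alpha$ that has nonzero Lyapunov exponents but is not uniformly hyperbolic. The first two maps can be taken arbitrarily close to an integrable map in $C^s$ for any $s<3$, and in $C^\infty$ when $\alpha$ is Liouville.

## 1. Introduction

Let $\mathbb T=\mathbb R/\mathbb Z$, and let $\|x\|$ be the distance from $x$ to $\mathbb Z$. A function $\phi:\mathbb T\to\mathbb R$ of zero mean defines an exact symplectic twist map of $\mathbb T\times\mathbb R$,
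$$F_\phi(x,y)=(x+y+\phi(x),\;y+\phi(x)).$$

By Birkhoff's theorem, essential invariant circles of twist maps are Lipschitz graphs. Arnaud [A11] proved that an irrational Mather measure has zero Lyapunov exponents if and only if its support is $C^1$-regular almost everywhere. She also proved that the support is uniformly hyperbolic if and only if it is nowhere $C^1$-regular. Arnaud and Berger [AB] showed that the exponents vanish on any irrational invariant circle of a $C^{1+\epsilon}$ twist map. These theorems leave three questions open.

**1. Can an invariant circle with minimal dynamics fail to be $C^1$?** This is [AB, Question 1]. Fayad and Krikorian ask it for $C^r$ maps with $r\ge2$ [FK, Question 26], and it sharpens a problem of Mather [MY, Problem 3.1.1]. The best known example, due to Avila and Fayad [AF], is a $C^1$ map. The nondifferentiable circles of Arnaud [A14] ($C^2$ maps) and Wang [W1, W2] ($C^\infty$ maps) are singular inside wandering intervals. Wang lists the minimal case as open.

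**2. Can an irrational invariant circle have a wandering arc?** This is Mather's [MY, Problem 3.1.3]. Herman [H] constructed $C^{3-\epsilon}$ examples for every irrational rotation number. Wang [W1, W2] recently constructed $C^\infty$ examples for a Lebesgue-null set of rotation numbers, all with unbounded partial quotients.

**3. Can an irrational Aubry–Mather set be nonuniformly hyperbolic?** This is asked in [A11]. Wang [W2] gave a $C^1$ example whose derivative is not Hölder continuous.

We answer all three questions in class $C^\infty$, with no arithmetic condition. Put
$$\tau(\alpha)=\sup\{\tau:\ \|q\alpha\|\le q^{-\tau}\text{ for infinitely many }q\}\in[1,\infty].$$

**Theorem A.** *Let $\alpha$ be irrational, $1\le s<2\tau(\alpha)+1$ and $\varepsilon>0$. Each of the following occurs for some $\phi\in C^\infty(\mathbb T)$ of zero mean with $\|\phi\|_{C^s}<\varepsilon$.*

*(I) $F_\phi$ has an invariant graph on which it is topologically conjugate to the rotation by $\alpha$. The graph is nondifferentiable at uncountably many points of every arc.*

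*(II) $F_\phi$ has an invariant graph of rotation number $\alpha$ with a wandering arc.*

**Theorem B.** *For every irrational $\alpha$ there is $\phi\in C^\infty(\mathbb T)$ of zero mean such that the action-minimizing measure of $F_\phi$ with rotation number $\alpha$ has nonzero Lyapunov exponents, while its support is not uniformly hyperbolic.*

For $\alpha$ of bounded type the threshold $2\tau+1=3$ is optimal. Indeed, if $\phi$ is small in $C^s$ with $s>3$, the unique invariant circle of rotation number $\alpha$ is $C^2$ [H, Ch. IV], and Denjoy's theorem applies to it. By [AB], the circle in (I) is also an Aubry–Mather set with zero exponents that lies in no $C^1$ graph. This solves in class $C^\infty$ another problem of [A11]. The real-analytic versions of the three questions are not settled here.

**Method.** We construct smooth invariant circles, all of rotation number $\alpha$, whose parametrizations have derivatives with very deep valleys. Orbit segments separated by a valley interact with a tiny strength $1/\Lambda$. A force only slightly larger than $1/\Lambda$ can therefore pin them to a prescribed staircase. On the flat parts of the staircase this creates new and much deeper valleys, so the step can be repeated.

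Several known ideas enter: Herman's formula (1) below, approximation by conjugation [AK], the anti-integrable limit [AA], and the amplification of small perturbations by passage near a saddle [GTS]. Large excursions of Jacobi fields are also exploited in [W1]. In Theorem B we insert gaps along Jacobi fields, as in [W2].

## 2. Hulls and the inductive step

Put $\Phi=2\,\mathrm{id}+\phi$. Orbits of $F_\phi$ correspond to solutions of $x_{n+1}+x_{n-1}=\Phi(x_n)$, with $y_n=x_n-x_{n-1}$. Suppose $g$ lifts an orientation-preserving circle homeomorphism and
$$g+g^{-1}=\Phi. \tag{1}$$
Then $\phi$ has zero mean, the graph of $\mathrm{id}-g^{-1}$ is invariant, and the dynamics on it is $g$.

A *hull* is a smooth map $K:\mathbb R\to\mathbb R$ with $K(t+1)=K(t)+1$ and $u=K'>0$. It determines $g$ by $g(K(t))=K(t+\alpha)$, and then $\Phi$ by (1). Thus
$$u(t+\alpha)+u(t-\alpha)=\Phi'(K(t))\,u(t). \tag{2}$$
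Let $B_r(K)$ be the maximum of $2$ and of the numbers $\sup|K^{(j)}|/u$ and $\sup|\Phi^{(j)}|$ for $1\le j\le r$.

For a Jacobi operator $(Jx)_n=P_nx_n-x_{n+1}-x_{n-1}$ and a positive sequence $U$, put $\rho_n=1/(U_nU_{n+1})$. Then
$$U_n\,(J(Uv))_n=\frac{v_n-v_{n+1}}{\rho_n}+\frac{v_n-v_{n-1}}{\rho_{n-1}}+U_n(JU)_n\,v_n. \tag{3}$$
The *resistance coordinate* of $U$ places the sites on a line, with $n$ and $n+1$ at distance $\rho_n$. If $JU=0$, the solutions of $Jx=0$ are $U$ times the affine functions of this coordinate.

Let $A$ be a large absolute integer, fixed in Section 4.

**Definition.** Let $q,Q$ be positive integers and $\beta=\|q\alpha\|$. A hull has *type* $(q,Q,\Lambda)$ if
$$q\le Q,\qquad \beta\ge 1/Q,\qquad Q^{20A}\le\Lambda\le e^Q,\qquad \Lambda^\beta\le2, \tag{T1}$$
$$Q^{-1}\le u(t)\Lambda^{\|qt\|}\le Q\ \text{ for all }t,\qquad B_2(K)\le Q. \tag{T2}$$

For such a hull put
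$$I(K)=K\Big(\Big[-\frac{\beta}{10q},\frac{\beta}{10q}\Big]\Big),\qquad \Delta_K(t,t')=\frac{K(t'+\alpha)-K(t+\alpha)}{K(t')-K(t)}.$$
The number $\Delta_K(t,t')$ is a difference quotient of $g$.

A *bottom* is a point $\theta$ with $\|q\theta\|=1/2$. Given a bottom, take $U_n=u(\theta+n\alpha)$ and $\nu=\lfloor 1/(4\beta)\rfloor$, and set
$$R^-=\sum_{-\nu\le n<0}\rho_n,\qquad R^+=\sum_{0\le n<\nu}\rho_n,\qquad G(K,\theta)=U_0^2\,\frac{R^-R^+}{R^-+R^+},$$
$$\mu^-=\frac{U_1}{U_0}\Big(1-\frac{\rho_0}{R^+}\Big),\qquad \mu^+=\frac{U_1}{U_0}\Big(1+\frac{\rho_0}{R^-}\Big).$$
By (2) and (3), $G(K,\theta)$ is the $(0,0)$ entry of the Green function of the Jacobi operator with coefficients $\Phi'(K(\theta+n\alpha))$ and zero boundary values at $\pm\nu$. Moreover
$$0<\mu^-<\sup\Phi',\qquad \mu^+-\mu^-=1/G(K,\theta). \tag{4}$$

**Proposition 1.** *There are absolute constants $Q_*,C_*\ge1$, and constants $C_r$ depending only on $r$, with the following property. Let $K$ have type $(q,Q,\Lambda)$ with $Q\ge Q_*$. Then there are $N\ge Q$, $\tilde q\ge Q^{10}$, and a hull $\tilde K$ of type $(\tilde q,\lceil e^{C_*N}\rceil,Q^{2AN})$ such that, for all $r\geq1$,*

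*(a) $B_r(\tilde K)\le(e^NB_r(K))^{C_r}$;*

*(b) $\|\tilde\Phi-\Phi\|_{C^r}\le(QB_{r+1}(K))^{C_r}/\Lambda$.*

*In addition, either one of the following can be arranged.*

*(I) We have $|K^{-1}\circ\tilde K-\mathrm{id}|\le Q^{-10}$. If $\theta,\tilde\theta$ are bottoms of $K,\tilde K$ with $|\theta-\tilde\theta|\le1/\tilde q$, then*
$$G(\tilde K,\tilde\theta)\le(1+Q^{-1})\,G(K,\theta)+Q^{-1}.$$
*Moreover, the two slopes $\Delta_{\tilde K}(\tilde\theta,\tilde\theta\pm\frac1{4\tilde q})$ are, in some order, $(1+O(Q^{-1}))\mu^-$ and $(1+O(Q^{-1}))\mu^+$, where $\mu^\pm$ belong to $(K,\theta)$.*

*(II) We have $I(\tilde K)\supset I(K)$.*

## 3. Proof of Theorem A from Proposition 1

**The first hull.** Choose $\tau\ge1$ with $s-1<2\tau$ such that $\beta=\|q\alpha\|\le q^{-\tau}$ for infinitely many $q$. Take such a $q$ large, and put
$$L=(\log\beta)^2,\qquad \Lambda_0=e^L,\qquad Q_0=\lceil\beta^{-2}\rceil.$$
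Fix a smooth $E>0$ with $E(\xi)=e^{-|\xi|}$ for $|\xi|\ge1$. Let $Y(\xi)=\sum_{j\in\mathbb Z}E(\xi-jL)$. Define $K_0$ by $K_0(0)=0$ and $K_0'(t)=L\,Y(Lqt)/\int E$. With $\xi=Lqt$ and $x=K_0(t)$,
$$\phi_0'(x)=\frac{Y(\xi+L\beta)+Y(\xi-L\beta)-2Y(\xi)}{Y(\xi)},\qquad \frac{dx}{d\xi}=\frac{Y(\xi)}{q\int E}.$$

Where $\operatorname{dist}(\xi,L\mathbb Z)>2$, the first expression is the constant $2\cosh(L\beta)-2$. Elsewhere $Y$ is bounded below. Hence $|\phi_0^{(r)}|\le C_r(L\beta)^2q^{r-1}$ for $r\ge1$. By interpolation,
$$\|\phi_0\|_{C^s}\le C_s\,\beta^2(\log\beta)^4q^{s-1},$$
which tends to $0$ as $q$ grows. For large $q$, the hull $K_0$ has type $(q,Q_0,\Lambda_0)$, and $B_r(K_0)\le C_rQ_0^r$.

**Convergence.** Iterate Proposition 1, always using the same variant. We get hulls $K_k$ of types $(q_k,Q_k,\Lambda_k)$, where $Q_{k+1}\ge e^{Q_k}$ and $\log\Lambda_{k+1}/\log Q_{k+1}$ is at least a positive constant times $\log Q_k$.

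Fix $r$, and put $e_k=\log B_{r+1}(K_k)/\log Q_k$. By (a),
$$e_{k+1}\le C_{r+1}\big(1+e_k(\log Q_k)/Q_k\big).$$
So $(e_k)$ is bounded, and the bound is uniform for all sufficiently large $q$. By (b), $\|\Phi_{k+1}-\Phi_k\|_{C^r}\le1/Q_k$ for all large $k$. This holds for all $k\ge0$ if $q$ is large enough in terms of $r$. Therefore $\phi_k\to\phi$ in $C^\infty$, and $\|\phi\|_{C^s}<\varepsilon$ if $q$ was chosen large.

By (1), the maps $g_k$ are uniformly bi-Lipschitz. A subsequence converges to a bi-Lipschitz $g$ of rotation number $\alpha$ with $g+g^{-1}=\Phi$.

**Variant (II).** For fixed $n\neq0$ and large $k$, the arcs $I(K_k)$ and $g_k^n(I(K_k))$ are disjoint in $\mathbb T$. Since $I(K_0)\subset I(K_k)$, the interior of $I(K_0)$ is wandering for $g$.

**Variant (I).** Since $|K_{k+1}-K_k|\le Q_k^{-9}$, the hulls converge uniformly to a continuous nondecreasing $K$ with $g(K(t))=K(t+\alpha)$. If $K$ were constant on an interval, it would be constant on all its translates by $\mathbb Z+\alpha\mathbb Z$, hence everywhere. So $K$ is a conjugacy. For every $k$ and $t$,
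$$K(t)=K_k(t')\quad\text{for some } t' \text{ with } |t'-t|\le2Q_k^{-10}. \tag{5}$$

Choose bottoms $\theta_k$ of $K_k$ with $|\theta_{k+1}-\theta_k|\le1/q_{k+1}$. They converge to a point $t_*$ with $|t_*-\theta_k|\le2Q_k^{-10}$. There are at least two choices at each step, and distinct bottoms of $K_k$ are at least $1/Q_k$ apart. We therefore obtain uncountably many points $t_*$.

The numbers $G(K_k,\theta_k)$ are bounded. Put $t_k^\pm=\theta_k\pm1/(4q_k)$. By (4), the slopes $\Delta_{K_k}(\theta_k,t_k^\pm)$ are bounded, and their difference stays away from $0$ for large $k$.

Now replace $K_k$ by $K$ and $\theta_k$ by $t_*$. By (5), this moves each argument of $K_k$ by at most $4Q_k^{-10}$. The intervals involved have length at least $1/(4Q_k)$, and $|K_k''|\le Q_kK_k'$. So each slope changes by a factor $1+O(Q_k^{-9})$. Hence $g$ is not differentiable at $K(t_*)$.

By (1), $g$ and $g^{-1}$ are differentiable at the same points. As $g$ is bi-Lipschitz, the set of nondifferentiability points is $g$-invariant. By minimality it is uncountable in every arc. ∎

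## 4. Proof of Proposition 1

Put $M=Q^{2A}$, so that $\Lambda\ge M^{10}$. The letter $C$ denotes absolute constants that are **independent of $A$**. We use three comparison symbols:

- $X\preceq Y$ means $|X|\le Q^CY$.
- $X\approx Y$ means that $X,Y>0$ and $X\preceq Y\preceq X$.
- $X\asymp Y$ means $C^{-1}\le X/Y\le C$.

We take $A$ much larger than the finitely many exponents $C$ that occur, and then $Q_*$ large. By (T1), $\beta<10^{-3}$. We write $B_r=B_r(K)$.

### 4.1. The staircase

Dirichlet's theorem, applied to $Q^A\alpha$, gives $\tilde q\in[Q^A,Q^{A+2}]$ with $\tilde\beta=\|\tilde q\alpha\|\le Q^{-2}$. Put
$$N=\beta/\tilde\beta\ge Q,\qquad d(t)=N\|\tilde qt\|.$$
No upper bound on $N$ is needed. Under $t\mapsto t+\alpha$, both $qt$ (mod $1$) and $N\tilde qt$ (mod $N$) move by steps of length $\beta$.

Let $\langle x\rangle\in[-\frac12,\frac12)$ represent $x$ mod $1$. On $W=\{t:\|qt\|<20\beta\}$ define
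$$\ell(t)=\tilde qt-\frac{\langle\tilde q\alpha\rangle}{\langle q\alpha\rangle}\langle qt\rangle.$$
Its derivative is a constant $\hat q$ with $|\hat q-\tilde q|\le1$. Also $|N\|\ell\|-d|\le20\beta$, and $\ell(t+\alpha)\equiv\ell(t)$ mod $1$ when $t,t+\alpha\in W$.

Fix a smooth even $\chi\ge0$ of integral $1$, supported in $[-2,2]$ and equal to a positive constant on $[-1,1]$. Define $S$ by $S(0)=0$ and $S'(x)=N\chi(N\|x\|)$. On $W$ put
$$T_0(t)=t+\big(S(\ell(t))-\ell(t)\big)/\hat q,\qquad T=D\circ T_0,$$
where $D$ depends on the variant.

In variant (I), $D=\mathrm{id}$. In variant (II), $D(t)=t+\sum_{|n|\le30}\zeta(t-n\alpha)$. Here $\zeta$ is smooth, periodic and supported in $\{\|t\|<\beta/(2q)\}$, so the summands have disjoint supports. We choose it so that
$$D'\ge\tfrac12,\qquad D(\pm1/M)=\pm\beta/(5q),\qquad |\zeta|\le\beta/(2q),\qquad |\zeta^{(r)}|\le M^{C_r}.$$

In both variants $T(t+1)=T(t)+1$, and
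$$T(t+\alpha)=T(t)+\alpha\ \text{ if } t,t+\alpha\in W,\qquad |T(t)-t|\le\beta/q,\qquad |T^{(r)}|\le M^{C_r}N^r, \tag{6}$$
$$T'\ge0,\qquad T'=0\text{ where }d\ge3,\qquad T'\ge N/C\text{ where }d\le\tfrac34. \tag{7}$$
In variant (I) we also have $|T(t)-t|\le2/\tilde q$.

### 4.2. Nodes and a comparison sequence

Fix $t\in\mathbb R$. Put $t_n=t+n\alpha$ and $\omega_n=\Lambda^{-\|qt_n\|}$. Then $\Lambda\omega_n^2\ge1$ and $\omega_{n+1}\asymp\omega_n$.

The *nodes* $\dots<n_i<n_{i+1}<\dots$ are the integers $n$ with $\langle qt_n\rangle\in[-\beta/2,\beta/2)$. They satisfy $|\beta(n_i-n_j)-(i-j)|\le\beta$. The intervals $[n_i,n_{i+1}]$ are the *cells*; each has $O(Q)$ sites. Let $n_{i(n)}$ be a node nearest to $n$, so that $\omega_n\asymp\Lambda^{-\beta|n-n_{i(n)}|}$.

For a positive sequence $U$, let $h_i[U]$ be the hat function that equals $1$ at $n_i$, vanishes at the other nodes, and is affine on each cell in the resistance coordinate of $U$. If $U\approx\omega$, then in that coordinate
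$$\text{each cell has length}\approx\Lambda,\qquad \operatorname{dist}(n,n_{i(n)})\preceq\omega_n^{-2}. \tag{8}$$

Given $a=(a_i)$ with $|a_i-t|\le2\beta/q$, define
$$u^i_n=u(a_i+n\alpha)\approx\omega_n,\qquad U^i=u^i\,h_i[u^i],\qquad U=\sum_iU^i.$$
If $i(n)=i$, then $h_i[u^i](n)\approx1$, because a resistance $\approx\Lambda$ separates $n$ from the other end of its cell. Together with (8), this gives
$$U_n\approx\omega_n,\qquad U_n-u_n^{i(n)}\preceq\frac1{\Lambda\omega_n},\qquad U_n^i\preceq\frac1{\Lambda\omega_n}\ \text{ if } i\ne i(n). \tag{9}$$
Also $U_{n_i}=u^i_{n_i}$. By (2) and (3), $U^i$ solves the Jacobi equation along the orbit $K(a_i+n\alpha)$ except at three nodes, where the defect is $\preceq1/\Lambda$.

Let $R_i(a)\approx\Lambda$ be the length of $[n_i,n_{i+1}]$ in the resistance coordinate of $U$. It depends only on $a_i,a_{i+1},n_i,n_{i+1}$. Each of the following changes multiplies it by a factor $\asymp1$:

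- Moving $a_i,a_{i+1}$ by at most $M^{-1/2}$. This follows from $|u'|\le Qu$.
- Moving an end of the cell by one site. The hats then change by $\preceq1/\Lambda$, and one resistance $\preceq1$ is added or removed.

### 4.3. The equation for the new hull

Put $z_i=T(t_{n_i})-n_i\alpha$. By (6), $T(t_n)=z_i+n\alpha$ for $|n-n_i|\le15$.

Consider a component $\Pi$ of $\{t:\|qt\|\le10\beta,\ d(t)\ge5\}$. Its length is at most $1/\tilde q$, and $T$ is constant on it. For $t\in\Pi$ take $i=i(0)$. As $t$ ranges over $\Pi$, the nodes $n_i,n_{i+1}$ move by at most one site, while $z_i,z_{i+1}$ stay constant by (7). Hence $R_i(z)\asymp R_\Pi$, where $R_\Pi$ is its value at one chosen point of $\Pi$. We make these choices periodically.

The values $T(\Pi)$ of distinct components are at least $1/(3\tilde q)$ apart. So there is a smooth periodic function $e$ with
$$e(T(\Pi))=\frac1{u(T(\Pi))^2R_\Pi},\qquad e\approx\frac1\Lambda,\qquad e'\preceq\frac{\tilde q}\Lambda,\qquad |e^{(r)}|\le\frac{M^{C_r}}\Lambda.$$
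Define the *stiffness*
$$\lambda(z)=M\,\chi\big(\|qz\|/(2\beta)\big)\,e(z).$$
The function $\lambda\circ T$ is supported in $\{\|qt\|\le5\beta\}$. Every term containing $\lambda\circ T$ or one of its derivatives is extended by zero outside $W$. We shall solve
$$\tilde K(t+\alpha)+\tilde K(t-\alpha)=\Phi(\tilde K(t))+\lambda(T(t))\,\big(\tilde K(t)-K(T(t))\big). \tag{10}$$

Put $\lambda_n=\lambda(T(t_n))$; it vanishes unless $|n-n_{i(n)}|\le5$. We look for $x_n=\tilde K(t_n)$ in the form
$$x_n=K(a_{i(n)}+n\alpha)+w_n,\qquad w_{n_i}=0,\qquad |w_n|\le\frac{\sqrt M}{\Lambda\omega_n},\qquad |a_i-t|\le\frac{2\beta}q. \tag{11}$$

### 4.4. The linearized equation

Let $x$ be any sequence of the form (11). Let $J$ be the Jacobi operator with coefficients $\Phi'(x_n)+\lambda_n$, and put $\mathcal Av=U\,J(Uv)$. This operator is symmetric and is given by (3).

By (9), $|x_n-K(a_i+n\alpha)|\,U_n^i\preceq\sqrt M/\Lambda$ for all $i$ and $n$. Since $|\Phi''|\le Q$, the last coefficient in (3) satisfies
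$$m_n:=U_n(JU)_n=\lambda_nU_n^2+O\big(Q^C\sqrt M\,\omega_n/\Lambda\big). \tag{12}$$
Write $h_i=h_i[U]$, $R_i=R_i(a)$, and
$$\kappa_i=\sum_{i(n)=i}\lambda_nU_n^2\approx M/\Lambda.$$

**Inside a cell.** Let $\gamma$ be the Dirichlet Green function of $\mathcal A-m$ on a cell of length $R$. If the sites $n,n'$ have resistance coordinates $0\le\xi\le\xi'\le R$, then $\gamma(n,n')=\xi(R-\xi')/R$. So $\gamma(n,n')\le\gamma(n,n)\preceq\omega_n^{-2}$, and (12) gives
$$\sum_{\rm cell}\gamma(n,n)|m_n|\le1/M. \tag{13}$$

Every nonnegative concave function $k$ on the cell satisfies $\gamma(n,n')k(n')\le\gamma(n',n')k(n)$. Thus $v\mapsto\gamma(mv)$ has norm at most $1/M$ for the weighted norm $\sup|v|/k$. We apply Neumann series with $k=h_i$, $k=1$ and $k(n)=\gamma(n,n)$, and obtain two facts.

First, there are sequences $\psi_i$ that agree with $h_i$ at the nodes and solve $\mathcal A\psi_i=0$ elsewhere, with
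$$\psi_i=(1+O(1/M))\,h_i,\qquad (\psi_i-h_i)(n)\preceq M/(\Lambda\omega_n^2). \tag{14}$$
The second bound follows from $\psi_i-h_i=-\gamma(m\psi_i)$.

Second, for any $f$ there is a unique $v^\circ$ that vanishes at the nodes and solves $\mathcal Av^\circ=f$ elsewhere. It satisfies
$$|v_n^\circ|\le(1+2/M)\sum_{\rm cell}\gamma(n',n')|f_{n'}|,\qquad |v_n^\circ|\le2\gamma(n,n)\sum_{\rm cell}|f_{n'}|. \tag{15}$$

**Reduction to the nodes.** Since $\mathcal A\psi_i$ and $(\mathcal A-m)h_j$ are supported on the nodes,
$$(\mathcal A\psi_i)_{n_j}=\sum_n h_j\,\mathcal A\psi_i=\sum_n h_i\,(\mathcal A-m)h_j+\sum_n m\,h_j\psi_i.$$
For $j=i+1$ this equals $-(1+O(1/M))/R_i$, by (13) and the identity $h_ih_{i+1}(n)=\gamma(n,n)/R_i$. The case $j=i-1$ is the same, with $R_{i-1}$. For $j=i$ it is $\asymp\kappa_i$, by (12).

Pairing with the $\psi_i$ now shows that $\mathcal Av=f$ is equivalent to
$$v=\sum_iy_i\psi_i+v^\circ,\qquad y_i=p_i^+y_{i+1}+p_i^-y_{i-1}+\hat f_i, \tag{16}$$
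where
$$p_i^+\asymp\frac1{\kappa_iR_i},\qquad p_i^-\asymp\frac1{\kappa_iR_{i-1}},\qquad \hat f_i=\frac{\sum_n\psi_i(n)f_n}{(\mathcal A\psi_i)_{n_i}}.$$

We have $p_i^\pm\approx1/M$. So for bounded $f$ there is a unique bounded solution, $y_i=\sum_j\Gamma_{ij}\hat f_j$. Here $\Gamma_{ij}>0$ is the sum, over nearest-neighbour paths from $i$ to $j$, of the products of the $p^\pm$ along the path. In particular, $J$ is invertible on $\ell^\infty$. From (8), (14) and (15),
$$\sup|f|\le1/\Lambda\quad\Longrightarrow\quad y_i\preceq\frac1M,\qquad v_n-y_{i(n)}\preceq\frac1{\Lambda\omega_n^2}. \tag{17}$$

### 4.5. Solving the equation

Write $a_i=z_i+b_i/M$ and $X_n=K(a_{i(n)}+n\alpha)$. Along the orbit of $t$, equation (10) reads $\mathcal E(b,w)=0$, where
$$\begin{aligned}\mathcal E_n={}&\big[\Phi(X_n)-X_{n+1}-X_{n-1}\big]+\big[\Phi(X_n+w_n)-\Phi(X_n)\big]-w_{n+1}-w_{n-1}\\&+\lambda_n\big[w_n+X_n-K(z_{i(n)}+n\alpha)\big].\end{aligned}$$
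Use the norm $\sup|b_i|$ for $b$, and the norm $\sup\Lambda\omega_n|\cdot|$ for $w$ and $\mathcal E$.

The first bracket vanishes except next to a jump of $i(n)$. There $\omega_n\asymp1/(\Lambda\omega_n)$, and the bracket equals $\pm[K(a_i+n'\alpha)-K(a_{i+1}+n'\alpha)]$ with $n'=n\pm1$. We have three estimates.

- $\mathcal E(0)\preceq1$. In variant (I), $\mathcal E(0)\preceq1/\tilde q$.
- On the ball of radius $\sqrt M$, $D\mathcal E-D\mathcal E(0)\preceq M^{-1/2}$. This follows term by term from $B_2\le Q$, $\lambda_n\preceq M/\Lambda$ and $|a_i-z_i|\le M^{-1/2}$.
- On the same ball, $(D\mathcal E)^{-1}\preceq1$. Indeed, $D\mathcal E(\dot b,\dot w)=J\dot x$. Writing $\dot x=Uv$ and $i=i(n)$ gives $\dot b_i=My_i$ and $\dot w_n=U_n(v_n-y_i)+(U_n-u_n^i)y_i$. Now use (9) and (17).

The contraction principle gives a solution with
$$\|(b,w)\|\preceq1,\qquad\text{and}\qquad \|(b,w)\|\preceq1/\tilde q\ \text{ in variant (I)}. \tag{18}$$

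To see that these solutions fit together, keep the $\lambda_n$ fixed and replace $z_i$ by $t+\sigma(z_i-t)$, with $0\le\sigma\le1$. Equivalently, replace $K(T(t))$ in (10) by $K(t+\sigma(T(t)-t))$. The same argument gives a continuous path of solutions that starts at $x_n=K(t_n)$, with $J$ invertible along it.

By the implicit function theorem in $\ell^\infty$, such a path is unique and depends smoothly on $t$. Uniqueness implies that its endpoint has the form $x_n=\tilde K(t+n\alpha)$, where $\tilde K$ is smooth, $\tilde K(t+1)=\tilde K(t)+1$, and (10) holds.

Now freeze the nodes and the weights, and let $t$ vary slightly. By (6), the derivatives of $\mathcal E$ of order at most $r$ in the variables $(b,w,Nt)$ are bounded by $(MB_{r+1})^{C_r}$. For the second bracket, write it as $w_n\int_0^1\Phi'(X_n+\sigma w_n)\,d\sigma$. Implicit differentiation gives
$$|\tilde K^{(r)}|\le(MB_{r+1})^{C_r}N^r\qquad(r\ge1). \tag{19}$$

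From now on, $J$, $U$ and $\Gamma$ refer to this solution.

### 4.6. The new valleys

We always have $\kappa_iR_i\approx M$. By the choice of $e$, together with (9) and (18), we have the sharper estimate
$$\kappa_iR_i\asymp M\qquad\text{whenever } d(t_{n_i})\ge6.$$
Only $O(1)$ of any $N$ consecutive nodes violate this condition, and $Q\le e^N$.

The weight of the direct path from $i$ to $j$ is therefore $M^{-|i-j|}$, up to a factor $Q^CC^{|i-j|}$. For a leftward path, this uses that the ratios $R_k/R_{k-1}$ telescope. There are at most $2^{|i-j|+2l}$ paths with $2l$ additional steps. Each has weight at most $M^{-l}$ times that of the direct path. So there is an absolute constant $\Theta\ge1$ with
$$Q^{-C}(\Theta M)^{-|i-j|}\le\Gamma_{ij}\le Q^C(\Theta/M)^{|i-j|}. \tag{20}$$
Appending one step to a path also shows that $\Gamma_{i,j\pm1}\preceq M\,\Gamma_{ij}$.

Let $\tilde u=\tilde K'$ and write $\tilde u(t_n)=U_nv_n$. Differentiating (10) gives $\mathcal Av=f$, with
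$$f_n=U_n\,T'(t_n)\Big[\lambda_n\,u(T(t_n))-\lambda'(T(t_n))\big(x_n-K(T(t_n))\big)\Big].$$
Split $f=\sum_jf^j$, where $f^j$ is supported in $|n-n_j|\le5$. On this set $T'(t_n)$ has a common value $z_j'\ge0$, by (6). Also $x_n-K(T(t_n))\preceq1/M$, by (18). Hence on this set
$$f_n^j=z_j'\big(\lambda_nU_n^2+O(Q^C\tilde q/\Lambda)\big).$$

Let $v^j=\mathcal A^{-1}f^j$, and suppose $z_j'>0$. Since $\tilde q\le Q^2\sqrt M$, the reduced source of $f^j$ is $\asymp z_j'$ at $j$. It is $\preceq z_j'/\Lambda$ at $j\pm1$ and zero elsewhere. Thus the node values of $v^j$ are $\asymp\Gamma_{ij}z_j'$. Its part $v^\circ$ is supported in the two cells adjacent to $n_j$. That part is $\preceq z_j'M/\Lambda$ by (15), which is negligible against the node values of these cells. Therefore
$$M^{-C}(\Theta M)^{-\beta|n-n_j|}\,z_j'\le v_n^j\le M^C(\Theta/M)^{\beta|n-n_j|}\,z_j'. \tag{21}$$

Each passage of $N\tilde qt_n$ through $0$ mod $N$ contains $O(1)$ nodes with $z_j'\ne0$. At least one of them has $d(t_{n_j})\le3/4$. Summing (21) over $j$ and using (6) and (7), we obtain
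$$M^{-C}(\Theta M)^{-d(t)}\le\frac{\tilde u(t)}{N\Lambda^{-\|qt\|}}\le M^C(\Theta/M)^{d(t)}. \tag{22}$$
In particular, $\tilde K$ is a hull. Since $M\le\Lambda\le e^N$ and $d\le N/2$,
$$e^{-CN}\le\tilde u(t)\,\tilde\Lambda^{\|\tilde qt\|}\le e^{CN},\qquad\text{where }\tilde\Lambda=M^N. \tag{23}$$

### 4.7. Proof of (a), (b) and the new type

By (10),
$$\tilde\Phi(x)-\Phi(x)=\lambda(Z(x))\,\big(x-K(Z(x))\big),\qquad Z=T\circ\tilde K^{-1}. \tag{24}$$

**Proof of (b).** Let $x=\tilde K(t)$. If $\|qt\|>5\beta$, then (24) vanishes near $x$. If $\|qt\|\le5\beta$ and $d(t)>3$, then $Z$ is constant near $x$. In the remaining case, $\tilde u(t)\ge M^{-C}N$ by (22). Applying (6) and (19) in the variable $Nt$ gives $|Z^{(r)}(x)|\le(MB_{r+1})^{C_r}$. Since $|\lambda^{(r)}|\le M^{C_r}/\Lambda$, statement (b) follows.

**Proof of (a).** Put $\varpi(t)=(2\Theta/M)^{d(t)}$. We have $|d(t_n)-d(t_{n'})|\le\beta|n-n'|$. So (15), (16) and (20) show that $J^{-1}$ has norm at most $M^C\Lambda\le e^{CN}$ for the weighted norm $\sup_n|f_n|/\varpi(t_n)$.

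We claim that
$$|\tilde K^{(r)}|\le(e^NB_r)^{C_r}\,\varpi. \tag{25}$$
For $r=1$ this follows from (22). For $r\ge2$, differentiate (10) $r$ times. This expresses $J$ applied to the bounded sequence $\tilde K^{(r)}(t_n)$ as a sum of terms of two kinds.

- Terms $\Phi^{(j)}(\tilde K)$, with $2\le j\le r$, multiplied by $j$ derivatives of $\tilde K$ of order less than $r$.
- Terms containing a derivative of $T$. These vanish unless $d\le3$, and there $\varpi\ge M^{-3}$.

By induction, all these terms are bounded by $(e^NB_r)^{C_r}\varpi$. This proves (25).

Since $\varpi\le e^{CN}\tilde u$, we obtain the required bound on $|\tilde K^{(r)}|/\tilde u$. The bound on $\tilde\Phi^{(r)}$ follows from (24) and (25), because $\tilde u\ge e^{-CN}$ wherever $Z$ is not locally constant. This proves (a).

**The new type.** Put $\tilde Q=\lceil e^{C_*N}\rceil$ with $C_*$ large. Then (23) and (a) with $r=2$ give (T2). In (T1), we have $\tilde\Lambda^{\tilde\beta}=M^\beta\le2$. The inequality $\tilde Q^{20A}\le Q^{2AN}$ holds once $\log Q_*\ge11C_*$. The other inequalities follow from $N\ge Q$, $\tilde q\le Q^{A+2}$ and $\tilde\beta\ge1/(QN)$.

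### 4.8. Variant (II)

Let $t=\tilde\beta/(10\tilde q)$. Then $T_0(t)\ge Nt/C\ge1/M$, so $T(t)\ge\beta/(5q)$. By (18), $\tilde K(t)-K(T(t))\preceq1/M$. On the other hand, $K(\beta/(5q))-K(\beta/(10q))\ge Q^{-C}$. Thus $\tilde K(t)>K(\beta/(10q))$. The left endpoint is treated in the same way.

### 4.9. Variant (I)

By (18), $a_i-t\preceq1/\tilde q$ and $w_n\preceq\omega_n/\tilde q$. So $K^{-1}\circ\tilde K-\mathrm{id}\preceq1/\tilde q$, which proves the first assertion.

Let $\theta,\tilde\theta$ be as in the statement, and let $|t-\tilde\theta|\le1/(4\tilde q)$. Number the nodes of $t$ so that $n_0<0<n_1$. On this cell,
$$U_n=(1+O(Q^{-2}))\,u(\theta+n\alpha).$$
Indeed, $u^0$ and $u^1$ satisfy this estimate, so their hats agree up to such a factor with the two hats of $u(\theta+n\alpha)$, which sum to $1$.

The resistances of the cell with $|n|\ge\nu$ have sum $\preceq\Lambda^{1/2}$, whereas $\rho_{-1},\rho_0,\rho_1\approx\Lambda$. Hence $h_0,h_1\approx1$ at $n=0,1$. Moreover, up to factors $1+O(Q^{-2})$,
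$$U_0^2\gamma(0,0)=G(K,\theta),\qquad \frac{U_1h_0(1)}{U_0h_0(0)}=\mu^-,\qquad \frac{U_1h_1(1)}{U_0h_1(0)}=\mu^+. \tag{26}$$

**The bound on $G$.** Take $t=\tilde\theta$ and solve $\mathcal Av=\delta_0$. Then $0\le y_i\preceq\Lambda/M$, so $v\ge0$ outside the cell. Since $U_0^2\preceq1/\Lambda$, (15) and (26) give
$$(J^{-1}\delta_0)_0=U_0^2v_0\le(1+Q^{-1})\,G(K,\theta)+Q^{-1}.$$
For $|n|\le\tilde\nu=\lfloor1/(4\tilde\beta)\rfloor$ we have $d(t_n)\ge N/4$. By (24), the coefficients of $J$ on this range equal $\tilde\Phi'(x_n)$. The difference between $J^{-1}\delta_0$ and the Dirichlet Green function on $[-\tilde\nu,\tilde\nu]$ solves the homogeneous equation with nonnegative boundary values. It is nonnegative, by (3) applied to the positive solution $\tilde u(t_n)$. So $G(\tilde K,\tilde\theta)\le(J^{-1}\delta_0)_0$, as required.

**The two slopes.** Write $\tilde u(t_n)=U_n(v_n^-+v_n^+)$, where $v^-=\sum_{j<0}v^j$ and $v^+=\sum_{j>0}v^j$. Only indices with $|j|\ge N/5$ contribute.

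The node values of $v^-$ are bounded and solve the homogeneous recurrence (16) for $i\ge1$. Hence $y_1\preceq y_0/M$. Symmetrically, $y_0\preceq y_1/M$ for $v^+$. By (14) and (26),
$$\frac{U_1v_1^\pm}{U_0v_0^\pm}=(1+O(Q^{-2}))\,\mu^\pm. \tag{27}$$

Put $\xi=N\tilde q(t-\tilde\theta)\in[-N/4,N/4]$. By (21), at $n=0,1$ one of the sequences $Uv^\pm$ is $e^{O(N)}M^{-N/2-\xi}$, and the other is $e^{O(N)}M^{-N/2+\xi}$. Which is which depends only on the sign of $\langle\tilde q\alpha\rangle$.

Integrate $\tilde u(t)$ and $\tilde u(t+\alpha)$ over each of the two halves $\xi\le0$ and $\xi\ge0$. On each half, one of the two terms dominates both integrals by a factor at least $e^{-CN}M^{N/4}\ge Q$. The dominant terms on the two halves are different. The ratios of these integrals are the slopes $\Delta_{\tilde K}(\tilde\theta,\tilde\theta\pm\frac1{4\tilde q})$, so (27) completes the proof. ∎

## 5. Proof of Theorem B

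We first construct a family of Jacobi operators, and then realize it on a minimizing Cantor set.

### 5.1. The operators

For a bounded function $P\le3$ on $\mathbb T$, let $J_t$ be the Jacobi operator on $\ell^2(\mathbb Z)$ with coefficients $P(t+n\alpha)$. Call $P$ *coercive* if $J_t\ge c$ for some $c>0$ and all $t$. In that case $J_t^{-1}=\frac15\sum_k(1-J_t/5)^k$ has positive entries, which decay exponentially with constants depending only on $c$.

Put $\eta_t=J_t^{-1}\delta_0/(J_t^{-1}\delta_0)_0$. This is the unique $\ell^2$ sequence with $\eta_t(0)=1$ and $(J_t\eta_t)_n=0$ for $n\ne0$. With $\Sigma(t)=\eta_t(1)+\eta_t(-1)$,
$$P(t)-\Sigma(t)=\min\{(J_tw,w):w_0=1\}>0. \tag{28}$$

Start with $P_0=3$. We obtain a coercive step function $P_j$ from $P_{j-1}$ by assigning a new value $p_j$ on an interval $(-t_j,t_j)$. The points $0,\pm t_1,\pm t_2,\dots$ will lie on distinct rotation orbits.

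Given $P_{j-1}$, choose $p_j$ with
$$\Sigma_{j-1}(0)<p_j<\min\big(P_{j-1}(0),\ \Sigma_{j-1}(0)+e^{-j^2}\big).$$
Let $J^*$ be the operator $J_0$ of $P_{j-1}$, with its coefficient at site $0$ lowered to $p_j$. By (28), $J^*$ is bounded below by a positive multiple of $J_0$.

Let $P^\delta$ equal $p_j$ on $(-\delta,\delta)$ and $P_{j-1}$ elsewhere. Given $m$, take $\delta$ small. Then on any $m$ consecutive sites, the coefficients of $J_t^\delta$ agree with those of $J_t$ or with those of a translate of $J^*$. Choose a partition of unity $\sum_k\chi_k^2=1$ by slowly varying functions, each supported on $m$ consecutive sites. The standard localization formula gives
$$(J_t^\delta w,w)\ge\sum_k(J_t^\delta\chi_kw,\chi_kw)-Cm^{-2}|w|^2.$$
Taking $m$ large shows that $P^\delta$ is coercive, uniformly for small $\delta$.

The uniform exponential bounds and the uniqueness of $\eta_t$ now give two limits in $\ell^1$ as $\delta\to0$. First, $\eta_t^\delta\to\eta_t^{j-1}$ for all $t\notin\{n\alpha:n\ne0\}$. Second, $\eta^\delta_{\pm\delta}\to\eta_0^{j-1}$. So we can choose $t_j=\delta<t_{j-1}/2$, with $t_1<1/8$, such that:

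- $|\eta_t^j-\eta_t^{j-1}|_{\ell^1}\le e^{-j^2}$ for $t\in\{0,\pm t_1,\dots,\pm t_{j-1}\}$, and also for all $t$ outside a set of measure $2^{-j-1}$;
- $|\eta^j_{\pm t_j}-\eta_0^{j-1}|_{\ell^1}\le e^{-j^2}$.

Let $P$, $\eta$, $\Sigma$ denote the limits as $j\to\infty$, and put $p=P(0)$. The sequences $\eta_0$ and $\eta_{\pm t_j}$ are uniformly bounded in $\ell^1$. They are nonnegative and solve the Jacobi equation off site $0$, so they are positive. We have
$$J_0\eta_0=0,\qquad |p_j-p|+|\Sigma(\pm t_j)-p|\le Ce^{-j^2}. \tag{29}$$

At a jump $t=\pm t_j$, the two one-sided limits of the operators differ only at site $0$. Applying (28) to both at each finite stage gives
$$\Sigma(t)\le\min\big(P(t-),P(t+)\big). \tag{30}$$

Finally, $\Sigma_0=3-\sqrt5<1$. So there is a set $\Omega$ of measure at least $1/4$ on which $P_j=3$ and $\Sigma_j<2$ for all $j$. By (28),
$$(J_tw,w)\ge w_0^2\qquad\text{for } t\in\Omega\text{ and finitely supported } w. \tag{31}$$

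### 5.2. The twist map

Let $K$ be the lifted distribution function of the probability measure
$$c\sum_{j\ge1}\sum_{\pm}2^{-j}\sum_{n\in\mathbb Z}\eta_{\pm t_j}(n)\,\delta_{\pm t_j+n\alpha},$$
where $c$ is the normalizing constant. The gaps $(K(t-),K(t+))$ have full measure, and their complement is a Cantor set $X$. Define $g(K(t\pm))=K((t+\alpha)\pm)$, and extend $g$ affinely to the gaps.

Then $g$ is a circle homeomorphism of rotation number $\alpha$, with minimal set $X$ and invariant measure $K_*\mathrm{Leb}$. Both $g$ and $g^{-1}$ are absolutely continuous, because they permute the gaps.

On the gap over $t$, the function $\Phi=g+g^{-1}$ has slope $P(t)$, except when $t=\pm t_j$, where it has slope $\Sigma(t)$. Thus $\Phi$ is affine on each of these exceptional gaps and between consecutive ones. The exceptional gaps have lengths $c2^{-j}$ and accumulate only at $x_*=K(0)$.

Let $V$ be a periodic primitive of $\Phi-2\,\mathrm{id}$. Fix a smooth $\xi\ge0$ on $[0,1]$, equal to $1$ near $0$ and to $0$ near $1$. On the gap $[a,b]$ over each $t=\pm t_j$, add to $V$ the function
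$$\frac{P(t-)-\Sigma(t)}2\,(x-a)^2\,\xi\Big(\frac{x-a}{b-a}\Big)+\frac{P(t+)-\Sigma(t)}2\,(b-x)^2\,\xi\Big(\frac{b-x}{b-a}\Big).$$
Call the result $\tilde V$. It is smooth away from $x_*$.

By (29), the $C^r$ norm of $\tilde V''+2-p$ on the gaps over $\pm t_j$ is at most $C_r2^{jr}e^{-(j-1)^2}$. Between the exceptional gaps, $\tilde V''+2$ takes the constant values $p_j\to p$. So all derivatives have limits at $x_*$, and $\tilde V\in C^\infty(\mathbb T)$.

Put $\phi=\tilde V'$. On $X$ we have $\tilde V=V$ and $\tilde V'=V'$. So the graph $\mathcal M$ of $\mathrm{id}-g^{-1}$ over $X$ is a minimal ordered invariant set of $F_\phi$. If $t$ is not on the orbit of any $\pm t_j$, the Jacobi operator along the orbit of $K(t)$ is $J_t$.

**The set $\mathcal M$ is action-minimizing.** Let $\mathcal S(x,x')=\frac12(x'-x)^2+V(x)$, and let $\mathcal U$ be a primitive of $\mathrm{id}-g^{-1}$. The function $\mathcal S(x,x')+\mathcal U(x)-\mathcal U(x')$ has partial derivatives $g(x)-x'$ and $g^{-1}(x')-x$. It is therefore constant on the graph of $g$ and attains its minimum there. So every $g$-orbit minimizes the action for $V$. By (30), $\tilde V\ge V$, with equality on $X$. Hence the orbits in $X$ also minimize the action for $\tilde V$.

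**It is not uniformly hyperbolic.** By (29), $\eta_0$ gives a nonzero tangent vector over $x_*$ whose full orbit is bounded.

**Its exponents are nonzero.** Consider the images of the vertical under $DF_\phi^{n}$ and $DF_\phi^{-n}$ at the point of $\mathcal M$ over $K(t)$. Their slopes differ by
$$\min\{(J_tw,w):\ w_0=1,\ w_k=0\text{ for }|k|\ge n\}.$$
The limits of these lines as $n\to\infty$ are the two Green bundles. By (31), they are transverse on a set of positive measure, hence almost everywhere by invariance and ergodicity. Arnaud proved that an irrational Mather measure whose Green bundles are almost everywhere transverse has nonzero Lyapunov exponents [A11, Theorem 24 of the arXiv version]. This proves Theorem B. ∎

## References

[A11] M.-C. Arnaud, *The link between the shape of the irrational Aubry–Mather sets and their Lyapunov exponents*, Ann. of Math. 174 (2011), 1571–1601; arXiv:0902.3266.

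[A14] M.-C. Arnaud, *Boundaries of instability zones for symplectic twist maps*, J. Inst. Math. Jussieu 13 (2014), 19–41.

[AA] S. Aubry and G. Abramovici, *Chaotic trajectories in the standard map. The concept of anti-integrability*, Physica D 43 (1990), 199–219.

[AB] M.-C. Arnaud and P. Berger, *The non-hyperbolicity of irrational invariant curves for twist maps and all that follows*, Rev. Mat. Iberoam. 32 (2016); arXiv:1411.7072.

[AF] A. Avila and B. Fayad, *Non-differentiable irrational curves for $C^1$ twist map*, Ergodic Theory Dynam. Systems 42 (2022), 491–499.

[AK] D. Anosov and A. Katok, *New examples in smooth ergodic theory. Ergodic diffeomorphisms*, Trans. Moscow Math. Soc. 23 (1970), 1–35.

[FK] B. Fayad and R. Krikorian, *Some questions around quasi-periodic dynamics*, Proc. ICM 2018.

[GTS] S. Gonchenko, D. Turaev and L. Shilnikov, *Homoclinic tangencies of arbitrarily high orders in conservative and dissipative two-dimensional maps*, Nonlinearity 20 (2007), 241–275.

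[H] M. Herman, *Sur les courbes invariantes par les difféomorphismes de l'anneau*, Vol. 1, Astérisque 103–104 (1983).

[MY] S. Marmi and J.-C. Yoccoz, *Some open problems related to small divisors*, in *Dynamical Systems and Small Divisors*, Lecture Notes in Math. 1784, Springer, 2002.

[W1] L. Wang, *Nondifferentiability on irrational invariant graphs of smooth area-preserving twist maps*, arXiv:2611.16294.

[W2] L. Wang, *Jacobi fields and Denjoy dynamics on Aubry–Mather sets*, arXiv:2612.10294.
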